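\documentclass[a4paper]{amsart}

\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\NS}{\operatorname{NS}(X)_{\mathbb{R}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title{The asymptotic BMT inequality on compact K\"ahler threefolds}
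\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the strong Bayer--Macr\`i--Toda (BMT) inequality holds at large volume, with its original constant and no correction term, on every compact K\"ahler threefold and for every K\"ahler class outside the real N\'eron--Severi group.
For the remaining K\"ahler classes it holds with a bounded correction.
The algebraic dimension controls the growth of the third Chern character in the volume parameter.
This growth is sublinear on every non-projective threefold, and there is none in algebraic dimension at most one.
The proof rests on a lower bound for the Yang--Mills energy of a stable sheaf with many sections.
As an application, the exponential central charge of every sufficiently large multiple of a K\"ahler class defines a Bridgeland stability condition.
\end{abstract}

\maketitle

\section{Introduction}
Bayer, Macr\`i, and Toda conjectured a Bogomolov--Gieseker type bound for the third Chern character of a tilt semistable object on a polarized threefold~\cite[Conjecture 1.3.1]{BMT14}.
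This BMT inequality can fail at small volume~\cite{Sch17,MS19}, which led to a version with a correction term $\Gamma$~\cite{BMSZ17}.
Rekuski proved the corrected inequality at large volume~\cite[Theorem A]{Rek26}, and Li--Liu--Perry--Zhao proved it at every volume~\cite{LLPZ26}.
The preprint~\cite{OAI26} removes the correction at large volume.
All of these results assume that the threefold is projective and that the K\"ahler class comes from an ample divisor.

Our main theorem removes both assumptions.
We state it in the parameterization of~\cite{Rek26}, with a K\"ahler class $\omega$ in place of the polarization; see Definition~\ref{def:tilt}.

\begin{maintheorem}\label{thm:A}
Let $(X,\omega)$ be a compact K\"ahler threefold.
There are constants $t_{0}>0$ and $M>0$, depending only on $(X,\omega)$, with the following property.
Let $D\in\NS$, write $t=w-\frac{1}{2}b^{2}$, and let $E\in\Coh_{b}^{D}(X)$ be $\nu_{b,w}^{D}$-semistable with $\nu_{b,w}^{D}(E)=b$.
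\begin{enumerate}
\item If $\omega\notin\NS$ and $t\geq t_{0}(1+b^{2})$ then
\[
\ch_{3}^{D+b\omega}(E)<\frac{t}{3}\,\omega^{2}\cdot\ch_{1}^{D+b\omega}(E).
\]
\item If $\omega\in\NS$ and $t\geq t_{0}$ then
\[
\ch_{3}^{D+b\omega}(E)\leq\Bigl(\frac{t}{3}+M\Bigr)\omega^{2}\cdot\ch_{1}^{D+b\omega}(E).
\]
\end{enumerate}
\end{maintheorem}

The inequality in (1) is the original BMT inequality.
It applies to every K\"ahler class on a non-projective threefold.
Taking $\omega$ integral and $D=\frac{1}{2}K_{X}$ in (2) recovers~\cite[Theorem A]{Rek26}.

We deduce Theorem~\ref{thm:A} from a finer bound involving the algebraic dimension $a(X)$.
By Moishezon's theorem, $X$ is projective exactly when $a(X)=3$.
In that case there is a unique $H\in\NS$ having the same degree as $\omega$ on every curve, and we set
\[
\kappa=\sqrt{\omega^{3}/H^{3}}.
\]
We have $\kappa\leq 1$, with equality only for $\omega\in\NS$ (Lemma~\ref{lem:kappa}).

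\begin{maintheorem}[Theorem~\ref{thm:main}]\label{thm:B}
The constants in Theorem~\ref{thm:A} can be chosen so that, whenever $t\geq t_{0}(1+b^{2})$,
\[
\frac{\ch_{3}^{D+b\omega}(E)}{\omega^{2}\cdot\ch_{1}^{D+b\omega}(E)}\leq\psi(t)+M|b|\sqrt{t},
\qquad\text{where}\qquad
\psi(t)=
\begin{cases}
M: & a(X)\leq 1\\
Mt^{2/3}: & a(X)=2\\
\frac{\kappa}{3}t+M: & a(X)=3.
\end{cases}
\]
\end{maintheorem}

Thus a term linear in $t$ is needed only on projective threefolds, and the coefficient $\frac{1}{3}$ is needed only for $\omega\in\NS$.

The proof goes as follows.
By Riemann--Roch, it is enough to bound the number of morphisms between $E$ and suitable line bundles.
If there are many, the cone of the evaluation map produces a slope stable sheaf $G$ of very small slope, whose number of sections is almost its rank or more.
Tilt semistability bounds the Yang--Mills energy of $G$ from above in terms of $t\,(h^{0}(G)-\ch_{0}(G))$.
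A heat kernel argument bounds the energy from below (Proposition~\ref{prop:energy}).
Finally, relations among the sections of $G$ give meromorphic functions, so $a(X)$ controls $h^{0}(G)-\ch_{0}(G)$ (Lemma~\ref{lem:excess}).
This proves Theorem~\ref{thm:B} for $a(X)\leq 2$.
For $a(X)=3$ we add a reduction to small volume in the direction of $H$.

As an application, we obtain the stability conditions predicted in~\cite{BMT14} at large volume, for every K\"ahler class.

\begin{maintheorem}[Theorem~\ref{thm:stability}]\label{thm:C}
Let $(X,\omega)$ be a compact K\"ahler threefold and let $B\in\NS+\R\omega$.
For all sufficiently large real $m$, the central charge $-\int_{X}e^{-B-im\omega}\ch$ on the double tilted heart is a locally finite Bridgeland stability condition on $D^{b}(X)$.
All skyscraper sheaves are stable.
\end{maintheorem}

\subsection*{Relation to other work}
For integral $\omega$, Theorem~\ref{thm:A}(2) is not new, and both \cite[Theorem 1.1]{LLPZ26} and \cite[Theorem 1.2]{OAI26} say more.
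The inequalities of \cite{CF26,Rek26,LLPZ26} start from stability conditions restricted from projective space~\cite{Li26}.
The proof in~\cite{OAI26} uses hyperplane sections and reduction modulo $p$.
None of these tools is available on a non-projective manifold, and we use none of them.

Several ideas below come from earlier work.
Bounding $\ch_{3}$ through Euler characteristics is the method of \cite{Mac14,BMS16}.
Evaluation cones are used to count sections in \cite{Li19,FKLR25}, and the latter paper reduces the corrected inequality to a statement about stable sheaves of small slope.
Hermitian--Einstein metrics and spectral estimates appear in~\cite{OAI26}, where they bound cohomology on surfaces.
Our use of the heat kernel is in the spirit of~\cite{LY83}.
Proposition~\ref{prop:projective} adapts the reduction to small volume of \cite{Mac14}, \cite[Section 5]{BMS16}, and \cite[Lemma 3.2]{Rek26}.

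Some natural strengthenings remain open.
We do not know whether the threshold in Theorem~\ref{thm:A}(1) can be made independent of $b$, whether $D$ can be an arbitrary real $(1,1)$-class, or whether the exponent $\frac{2}{3}$ is optimal.
The support estimate in Theorem~\ref{thm:stability} controls $\omega\cdot\ch_{2}$ but not the whole class $\ch_{2}$.

\subsection*{Notation}
In this paper $X$ is a connected compact K\"ahler manifold of dimension three, and $\omega$ denotes both a K\"ahler form and its class.
The theorems above are unaffected by rescaling $\omega$, so we assume $\omega^{3}=1$.
Functions are integrated against $\omega^{3}$.
We write $x\lesssim y$ if $x\leq Cy$ for a constant $C>0$ depending only on $(X,\omega)$.
The letter $C$ always denotes such a constant.

The space $\NS\subseteq H^{1,1}(X,\R)$ is spanned by the classes of line bundles.
By the Hodge index theorem, the formula $\|x\omega+\xi\|^{2}=x^{2}-\omega\cdot\xi^{2}$, where $\omega^{2}\cdot\xi=0$, defines a norm on $H^{1,1}(X,\R)$.
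The class of an effective divisor or curve is bounded by a constant times its degree.
Since these classes lie in a lattice, nonzero effective divisors and curves have degree $\gtrsim 1$.

By $D^{b}(X)$ we mean the derived category of $\cO$-modules with bounded coherent cohomology, where $\cO=\cO_{X}$.
For Chern characters, Hirzebruch--Riemann--Roch, and Serre duality in this setting see \cite{Gri10,OTT81,RR70}.
We set $\ch^{B}=e^{-B}\ch$.

\section{Preliminaries}
The usual references for tilt stability assume projectivity, so we prove the facts that we need.
For $B\in H^{1,1}(X,\R)$ and $t>0$ write
\[
r=\ch_{0},\qquad c_{B}=\omega^{2}\cdot\ch_{1}^{B},\qquad f_{B,t}=\omega\cdot\ch_{2}^{B}-t\ch_{0}.
\]
We drop the subscripts when they are clear.

\subsection{Slope stability}
The slope of a coherent sheaf is $\mu_{B}=c_{B}/r$, or $+\infty$ if $r=0$.
The words \emph{degree} and \emph{slope} refer to $B=0$ unless a twist is indicated.
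Harder--Narasimhan (HN) and Jordan--H\"older filtrations exist~\cite[Chapter V]{Kob87}.
Let $W$ be a semistable torsion-free sheaf and write $\ch_{1}^{B}(W)=r(W)(\mu\omega+\xi)$ with $\omega^{2}\cdot\xi=0$.
The Bogomolov--Gieseker inequality~\cite{BS94} says that
\begin{equation}\label{eq:BG}
2f_{B,t}(W)\leq r(W)\bigl(\mu^{2}-\|\xi\|^{2}-2t\bigr).
\end{equation}

\subsection{Tilt stability}
\begin{definition}\label{def:tilt}
The heart $\Coh_{B}(X)$ consists of the complexes $E$ with cohomology in degrees $-1$ and $0$ such that all HN factors of $\cH^{-1}(E)$ have $\mu_{B}\leq 0$ and all HN factors of $\cH^{0}(E)$ have $\mu_{B}>0$.
On this heart set $\nu_{B,t}=f_{B,t}/c_{B}$, or $+\infty$ if $c_{B}=0$.
A nonzero object $E$ is \emph{$\nu_{B,t}$-semistable} if $\nu_{B,t}(F)\leq\nu_{B,t}(E/F)$ whenever $0\neq F\subsetneq E$.

For $B=D+b\omega$ and $t=w-\frac{1}{2}b^{2}$, the notation of the introduction is $\Coh_{b}^{D}(X)=\Coh_{B}(X)$ and $\nu_{b,w}^{D}=\nu_{B,t}+b$.
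\end{definition}

We have $c\geq 0$ on $\Coh_{B}(X)$.
If $c(E)=0$ then $\cH^{0}(E)$ has dimension at most one and $\cH^{-1}(E)$ is zero or semistable with $\mu_{B}=0$.
By \eqref{eq:BG}, such an $E$ is either a zero-dimensional sheaf or satisfies $f(E)\gtrsim\min\{1,t\}$.
Hence an object of finite slope $\nu$ is semistable exactly when all its nonzero subobjects satisfy $c>0$ and $f-\nu c\leq 0$.

Neither $c$ nor $f$ need have discrete image.
We therefore use the following variant of the polygon argument for HN filtrations (cf.\ \cite{Bay19}).

\begin{lemma}\label{lem:criterion}
Let $x,y$ be additive real functions on an abelian category such that $x\geq 0$, and $y\geq 0$ whenever $x=0$.
Assume the following.
\begin{enumerate}
\item Every object has a largest subobject with $x=0$.
\item The function $y$ is bounded above on the subobjects of each object.
\item There is $\epsilon>0$ such that $x(Q)=y(Q)=0$ whenever $x(Q)<\epsilon$, $y(Q)>-\epsilon$, and $y<\epsilon$ on all subobjects of $Q$.
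\end{enumerate}
Then HN filtrations exist for the slope $y/x$.
\end{lemma}
\begin{proof}
Fix $E$ with $x(E)>0$.
Write $v=(x,y)$ and $\mathcal{S}=\{v(F):F\subseteq E\}$.
Let $P$ be the closed convex hull of $\mathcal{S}+\{0\}\times\R_{\leq 0}$.
By (2), the extreme points of $P$ form a compact subset of its upper boundary.
They lie in the closure of $\mathcal{S}$.

Let $p$ be an extreme point, and suppose $v(F)$ and $v(F')$ tend to $p$.
Then $v(F\cap F')+v(F+F')$ tends to $2p$.
Both summands stay in a bounded part of $P$, so both tend to $p$.
Since $P$ is closed, subobjects between $F\cap F'$ and $F$ have $y\leq y(p)+o(1)$.
Thus (3) eventually applies to $F/(F\cap F')$, and likewise to $F'/(F\cap F')$.
This gives $v(F)=v(F')$.
Hence $p$ is an isolated point of $\mathcal{S}$.

It follows that there are finitely many extreme points $p_{0},\dots,p_{m}=v(E)$, which we order by $x$.
By (1), we can choose $F_{i}\subseteq E$ with $v(F_{i})=p_{i}$ such that $E/F_{i}$ has no nonzero subobject with $x=0$.
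The points $v(F_{i}\cap F_{i+1})$ and $v(F_{i}+F_{i+1})$ have sum $p_{i}+p_{i+1}$, so they lie on the edge $[p_{i},p_{i+1}]$.
Thus $x(F_{i}+F_{i+1})=x(F_{i+1})$, and so $F_{i}\subseteq F_{i+1}$.
The nonzero $F_{i}$ form the required filtration.
\end{proof}

\begin{lemma}\label{lem:points}
Let $\mathcal{C}$ be the heart of a bounded $t$-structure on $D^{b}(X)$ containing all sheaves of dimension at most one.
Suppose $E\in\mathcal{C}$ has cohomology in degrees $-2,-1,0$ and $\cH^{-2}(E)$ is torsion-free.
Then the zero-dimensional sheaves which are subobjects of $E$ in $\mathcal{C}$ have bounded length.
\end{lemma}
\begin{proof}
Let $0\neq Q\in\mathcal{C}$ and let $m$ be maximal with $\sExt^{m}(Q,\cO)\neq 0$.
The derived dual of $Q$ has a nonzero morphism to some $\cO_{x}[-m]$.
Dualizing gives a nonzero morphism $\cO_{x}[m-3]\to Q$, so $m\leq 3$.
If $T\subseteq E$ is zero-dimensional, taking $Q=E/T$ shows that $\sExt^{3}(E,\cO)$ surjects onto $\sExt^{3}(T,\cO)$.

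By hypothesis, $\sExt^{3}(E,\cO)$ has dimension at most one.
A pure one-dimensional quotient $P$ of it would give a nonzero morphism $\sExt^{2}(P,\cO)[1]\to E$ in the same way.
This is impossible, so $\sExt^{3}(E,\cO)$ has finite length.
\end{proof}

\begin{lemma}\label{lem:HN}
For all $B\in H^{1,1}(X,\R)$ and $t>0$, HN filtrations exist for $\nu_{B,t}$.
\end{lemma}
\begin{proof}
We check the conditions of Lemma~\ref{lem:criterion} for $(x,y)=(c,f)$, starting with (2).
Let $F\subseteq E$.
Let $I_{0}$ and $I_{1}$ be the torsion subsheaf and the torsion-free quotient of the image of $\cH^{0}(F)\to\cH^{0}(E)$, and put $W=\cH^{-1}(E/F)$.
Then
\[
[F]=[I_{0}]+[I_{1}]+[W]-[\cH^{-1}(E)].
\]
The sum of $|c|$ over the HN factors of $W$ is at most $c(E)$.
The corresponding sum for $I_{1}$ is bounded, because the rank and maximal slope of $I_{1}$ are bounded above and $c(I_{1})\geq -c(E)$.
So \eqref{eq:BG} bounds $f(W)$ and $f(I_{1})$ from above.

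It remains to bound $f$ on the subsheaves of a fixed torsion sheaf $T$.
Such boundedness is preserved by extensions.
Since degrees of divisors are bounded below, we may assume that for each $T'\subseteq T$ either $T'$ or $T/T'$ has dimension at most one.
Then $f(T')\leq\max\{f(T_{1}),f(T)\}$, where $T_{1}$ is the largest subsheaf of dimension at most one.
This proves (2).

By (2), in an ascending chain of subobjects with $c=0$ the successive quotients are eventually zero-dimensional.
The chain stabilizes by Lemma~\ref{lem:points}, which proves (1).

Let $Q$ be as in (3) with $\epsilon$ small.
Its quotients have $f>-2\epsilon$.
The HN factors of $\cH^{-1}(Q)$ and of $\cH^{0}(Q)/\mathrm{torsion}$ have $|\mu_{B}|<\epsilon$, so they have $f<-t/2$ by \eqref{eq:BG}.
Hence there are no such factors, and $Q$ is a torsion sheaf.
Since $c(Q)<\epsilon$ and $f(Q)<\epsilon$, it is zero-dimensional.
\end{proof}

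The next lemma replaces the discriminant inequalities of~\cite[Theorem 3.5]{BMS16}.

\begin{lemma}\label{lem:support}
Let $E$ be $\nu_{B,t}$-semistable of finite slope $\nu$.
Let $W$ be $\cH^{0}(E)/\mathrm{torsion}$ or $\cH^{-1}(E)$, and write $\pm\ch_{1}^{B}(W)=d\omega+\xi$ with $\omega^{2}\cdot\xi=0$, using the sign $+$ in the first case and $-$ in the second.
\begin{enumerate}
\item The $\mu_{B}$-slope $\mu$ of each HN factor of $W$ satisfies $\mu^{2}-2\nu\mu\geq 2t$.
\item We have $\sqrt{\|\xi\|^{2}+2t\,r(W)^{2}}\leq\bigl(1+2|\nu|/\sqrt{2t}\bigr)d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Order the HN factors of $W$ by increasing $|\mu_{B}|$ and write their classes $\ch_{1}^{B}$ as $r_{i}(\mu_{i}\omega+\xi_{i})$.
In the first case, the first $j$ factors form a quotient of $E$.
In the second case, their shifts form a subobject.
In both cases semistability and \eqref{eq:BG} give
\[
\sum_{i\leq j}r_{i}\bigl(\mu_{i}^{2}-2\nu\mu_{i}-\|\xi_{i}\|^{2}-2t\bigr)\geq 0\qquad\text{for all }j.
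\]
The case $j=1$ implies (1).
Summation by parts with the decreasing weights $1/|\mu_{i}|$ gives $\sum_{i}r_{i}(\|\xi_{i}\|^{2}+2t)/|\mu_{i}|\leq d+2|\nu|r(W)$.
Let $z$ be the left side of (2).
The triangle and Cauchy--Schwarz inequalities give
\[
z^{2}\leq\Bigl(\sum_{i}r_{i}\sqrt{\|\xi_{i}\|^{2}+2t}\Bigr)^{2}\leq d\bigl(d+2|\nu|r(W)\bigr)\leq d^{2}+\frac{2|\nu|d}{\sqrt{2t}}\,z,
\]
and (2) follows.
\end{proof}

\begin{corollary}\label{cor:support}
Assume $t\geq 1$ and let $E$ be $\nu_{B,t}$-semistable.
\begin{enumerate}
\item We have $|r(E)|+\|\ch_{1}^{B}(E)\|\lesssim c(E)+|f(E)|$. Moreover, $c(E)+|f(E)|\gtrsim 1$ unless $E$ is a zero-dimensional sheaf.
\item If $|\nu_{B,t}(E)|\leq\sqrt{t}$ then $\sqrt{t}\,|r(E)|+\|\ch_{1}^{B}(E)\|\lesssim c(E)$ and $c(E)\gtrsim 1$.
\end{enumerate}
\end{corollary}
\begin{proof}
If $c(E)=0$ then this follows from \eqref{eq:BG}.
Otherwise $c(E)$ is the sum of the two numbers $d$ in Lemma~\ref{lem:support} and the degree of the torsion subsheaf of $\cH^{0}(E)$.
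This gives the upper bounds.
For the lower bounds, either one of the sheaves $W$ has positive rank, or $c(E)$ is the degree of a nonzero effective divisor.
\end{proof}

\subsection{Varying the parameters}
\begin{lemma}[cf.\ {\cite[Lemma 4.3]{BMS16}}]\label{lem:line}
Let $E$ be $\nu_{B,t}$-semistable of finite slope $\nu$, and assume $s^{2}-2\nu s<2t$.
Then $E\in\Coh_{B+s\omega}(X)$, and every nonzero subobject $F\subseteq E$ in this heart satisfies
\[
c_{B+s\omega}(F)>0\qquad\text{and}\qquad f_{B,t}(F)-\nu c_{B}(F)\leq 0.
\]
In particular, $E$ is $\nu_{B+s\omega,t'}$-semistable of slope $\nu-s$ for $t'=t+\nu s-\frac{1}{2}s^{2}$.
\end{lemma}
\begin{proof}
The first claim follows from Lemma~\ref{lem:support}(1).
That lemma also shows that all HN factors of $\cH^{-1}(E)$ have $\mu_{B}<s$.
So if $c_{B+s\omega}(F)=0$ then $F$ is a sheaf of dimension at most one, and semistability excludes a nonzero morphism $F\to E$.

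Put $g=f_{B,t}-\nu c_{B}$.
By \eqref{eq:BG}, $g(W)\leq 0$ if all HN factors of $W$ have $\mu_{B}$ between $0$ and $s$.
If $s>0$, let $W\subseteq\cH^{-1}(E/F)$ be the part of the HN filtration with $\mu_{B}\in(0,s]$, and let $F'\subseteq E$ be the preimage of $W[1]\subseteq E/F$.
If $s<0$, let $W$ be the quotient of $\cH^{0}(F)$ formed by the HN factors with $\mu_{B}\in(s,0]$, and let $F'$ be the kernel of $F\to W$.
In both cases $F'$ and $E/F'$ lie in $\Coh_{B}(X)$, so $g(F)=g(F')+g(W)\leq 0$.
The last claim holds because $g=f_{B+s\omega,t'}-(\nu-s)c_{B+s\omega}$.
\end{proof}

\begin{lemma}\label{lem:continuity}
Let $E$ be $\nu_{B,t}$-semistable of slope $\nu$, where $t\geq 2$ and $|\nu|\leq\sqrt{t}$.
If $\delta=\|B'-B\|+|t'-t|$ is small, then $E\in\Coh_{B'}(X)$ and its $\nu_{B',t'}$-HN factors have slopes $\nu+O(\delta)$.
The constants depend only on $(X,\omega)$ and an upper bound for $t$.
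\end{lemma}
\begin{proof}
We have $\Coh_{B'}(X)=\Coh_{B+s\omega}(X)$ for $s=\omega^{2}\cdot(B'-B)$, so Lemma~\ref{lem:line} applies.
The first HN factor $F$ therefore has finite slope $\nu'$ and satisfies $(f_{B,t}-\nu c_{B})(F)\leq 0$.
By Corollary~\ref{cor:support}(1), replacing $(B,t)$ with $(B',t')$ changes the left side by $O(\delta)(1+|\nu'|)c_{B'}(F)$.
Hence $\nu'\leq\nu+O(\delta)$.
The last HN factor is treated in the same way.
\end{proof}

\section{Stable sheaves with many sections}
In this section $G$ is a stable reflexive sheaf of rank $\rho$ and degree $d\geq 0$.
It is essential that all constants are independent of $\rho$.

\subsection{Hermitian--Einstein metrics}
The sheaf $G$ is locally free on the complement $X^{\circ}$ of a finite set $\Sigma$.
By \cite[Theorems 2 and 3]{BS94}, $G|_{X^{\circ}}$ has a smooth Hermitian metric whose curvature $\Theta$ is square integrable and satisfies $i\Lambda\Theta=\lambda\cdot\mathrm{id}$ for a constant $\lambda$.
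Moreover, every $s\in H^{0}(G)$ has bounded norm.
We write $\nabla$ for the Chern connection, $|\cdot|$ for Hilbert--Schmidt norms, $|\cdot|_{\mathrm{op}}$ for operator norms, and $\Delta=-d^{*}d$.
The \emph{energy} of $G$ is
\[
Y=\int|\Theta|^{2}.
\]

Fix cutoff functions $\chi_{\epsilon}$ which vanish within distance $\epsilon$ of $\Sigma$, equal one beyond distance $2\epsilon$, and have $k$-th derivatives of size $O(\epsilon^{-k})$.
These derivatives are supported on a set of volume $O(\epsilon^{6})$.

A closed form of positive degree differs from one vanishing near $\Sigma$ by $d\theta$, for a smooth form $\theta$ vanishing at $\Sigma$.
The Chern forms of degree two and four are integrable, so Stokes' theorem applied to $\chi_{\epsilon}\theta$ shows that they pair to zero with $d\theta$.
Hence they compute $\ch_{1}(G)$ and $\ch_{2}(G)$.
The usual pointwise identities then give
\begin{equation}\label{eq:chernWeil}
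\lambda=6\pi d/\rho,\qquad Y=\lambda^{2}\rho-48\pi^{2}\,\omega\cdot\ch_{2}(G).
\end{equation}

\begin{lemma}\label{lem:sup}
Let $s\in H^{0}(G)$ satisfy $\int|s|^{2}=1$.
Then $\int|\nabla s|^{2}=\lambda$, and
\begin{equation}\label{eq:bochner}
\Delta|s|^{2}=2|\nabla s|^{2}-2\lambda|s|^{2}
\end{equation}
holds on $X$ in the sense of distributions.
Moreover, both $\sup|s|^{2}$ and $h^{0}(G)/\rho$ are at most $C(1+\lambda)^{3}$, and at most $1+C\lambda$ if $d\leq\rho$.
\end{lemma}
\begin{proof}
On $X^{\circ}$ we have $\nabla^{*}\nabla s=\lambda s$, which gives \eqref{eq:bochner} there.
Since $s$ is bounded, integrating against $\chi_{\epsilon}$ gives $\int|\nabla s|^{2}=\lambda$.
Integrating against $\chi_{\epsilon}$ times a test function extends \eqref{eq:bochner} to $X$.

Thus $u=|s|^{2}$ satisfies $-\Delta u\leq 2\lambda u$, and so $u\leq e^{2\lambda\tau}e^{\tau\Delta}u$.
The heat kernel is $\lesssim\tau^{-3}$ for $\tau\leq 1$, and $\tau=1/(1+\lambda)$ gives the first bound.
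Green's formula, with a nonnegative Green function, gives $u\leq 1+C\lambda\sup u$ and hence the second.
If $s_{i}$ is an orthonormal basis of $H^{0}(G)$, these bounds control the operator norm of $\sum s_{i}s_{i}^{*}$ on each fiber.
The integral of its trace is $h^{0}(G)$.
\end{proof}

The same proof applies on a compact K\"ahler manifold of dimension $a\leq 2$, where $\Sigma$ is empty and the exponent $3$ becomes $a$.

\subsection{A lower bound for the energy}
\begin{proposition}\label{prop:energy}
Assume $0<d\leq\rho$ and put $\delta=\max\{\rho-h^{0}(G),0\}$.
\begin{enumerate}
\item We have $\|\ch_{1}(G)\|\lesssim d+\sqrt{Y(d+\delta)}$.
\item There is $\eta>0$, depending only on $(X,\omega)$, such that $d+\delta\leq\eta\rho$ implies $Y\gtrsim\sqrt{\rho d}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $N=\rho-\delta$ and choose orthonormal sections $s_{1},\dots,s_{N}$.
At each point of $X^{\circ}$ they define a map $S:\mathbb{C}^{N}\to G$.
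Lemma~\ref{lem:sup} gives $|S|_{\mathrm{op}}^{2}\leq 1+C\lambda$, so
\begin{equation}\label{eq:frame}
\int|1-SS^{*}|^{2}\leq\rho-2N+(1+C\lambda)N\lesssim d+\delta.
\end{equation}

Fix a closed $(2,2)$-form $\Omega$.
The identity $\partial\bar{\partial}|s_{i}|^{2}=\langle\nabla s_{i},\nabla s_{i}\rangle-\langle\Theta s_{i},s_{i}\rangle$ extends across $\Sigma$ in the same way as \eqref{eq:bochner}.
Wedging with $\Omega$ and summing gives $|\int_{X}\tr(\Theta SS^{*})\wedge\Omega|\lesssim\lambda N\lesssim d$.
By \eqref{eq:frame}, $|\int_{X}\tr(\Theta(1-SS^{*}))\wedge\Omega|\lesssim\sqrt{Y(d+\delta)}$.
Letting $\Omega$ run through a basis of $H^{2,2}(X)$ proves (1).

For (2), we may assume $N\geq\rho/2$.
The forms $\alpha_{i}=\lambda^{-1/2}\nabla s_{i}$ are orthonormal sections of $G\otimes\Omega_{X}^{1}$ over $X^{\circ}$.
Let $\cL$ be the Friedrichs extension of $\nabla^{*}\nabla$ on this bundle.
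For $0<\tau\leq 1$ put
\[
\zeta_{i}=e^{-\tau\cL}\alpha_{i},\qquad\varphi(\tau)=\sum_{i}\int\langle\alpha_{i},\zeta_{i}\rangle.
\]
Let $A$ and $Z$ be the pointwise maps $\mathbb{C}^{N}\to G\otimes\Omega_{X}^{1}$ defined by the $\alpha_{i}$ and the $\zeta_{i}$.
The Kato--Simon inequality states that $|e^{-\tau\cL}\alpha|\leq e^{\tau\Delta}|\alpha|$ for every square integrable $\alpha$; it does not require completeness~\cite[Chapter VII]{Gun17}.
The $\alpha_{i}$ are orthonormal, so the heat kernel bound gives
\begin{equation}\label{eq:Zbound}
|Z|_{\mathrm{op}}\lesssim\tau^{-3/2}
\end{equation}
at every point.
We estimate $\varphi$ in three steps.

\emph{Step 1: short time.}
The bundle $G\otimes\Omega_{X}^{1}$ has mean curvature bounded by $C$.
Hence the Bochner--Kodaira identity gives $\int|\nabla\alpha|^{2}\lesssim\int(|\bar{\partial}\alpha|^{2}+|\alpha|^{2})$ for compactly supported $\alpha$.
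We apply this to $\chi_{\epsilon}\alpha_{i}$.
Testing \eqref{eq:bochner} against $1-\chi_{2\epsilon}$ shows that $|\alpha_{i}|^{2}$ has integral $O(\epsilon^{4})$ within distance $2\epsilon$ of $\Sigma$.
So $\int|d\chi_{\epsilon}|^{2}|\alpha_{i}|^{2}\to 0$.
Since $\bar{\partial}\nabla s_{i}=\Theta s_{i}$, each $\alpha_{i}$ lies in the form domain of $\cL$ and $\sum\int|\nabla\alpha_{i}|^{2}\lesssim N+Y/\lambda$.
By the spectral theorem,
\begin{equation}\label{eq:step1}
N-\varphi(\tau)\lesssim\tau(N+Y/\lambda).
\end{equation}

\emph{Step 2: the derivative.}
Since $\Lambda\Theta$ is parallel, the K\"ahler identities give $d_{\nabla}^{*}\Theta=0$.
Differentiating $\nabla^{*}\nabla s_{i}=\lambda s_{i}$ and commuting derivatives therefore gives
\[
|\nabla^{*}\nabla\alpha_{i}-\widehat{\Theta}\alpha_{i}|\lesssim|\alpha_{i}|.
\]
Here $\widehat{\Theta}$ is an endomorphism of $G\otimes\Omega_{X}^{1}$ obtained by contraction with $\Theta$, so $|\widehat{\Theta}|\lesssim|\Theta|$.
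The error comes from $\lambda$ and the Ricci curvature.
As $\zeta_{i}$ is bounded, $\chi_{\epsilon}\zeta_{i}\to\zeta_{i}$ in the form norm, and we may integrate by parts.
Using \eqref{eq:Zbound}, we obtain
\begin{equation}\label{eq:step2}
-\varphi'(\tau)=\sum_{i}\int\langle\nabla\alpha_{i},\nabla\zeta_{i}\rangle\lesssim N+\sqrt{N}\Bigl(\int|\widehat{\Theta}^{*}Z|^{2}\Bigr)^{1/2}\lesssim N+\tau^{-3/2}\sqrt{NY}.
\end{equation}

\emph{Step 3: fixed time.}
Consider the matrix-valued function $h=S^{*}S$.
Polarizing \eqref{eq:bochner} gives $\Delta h=2\lambda(A^{*}A-h)$.
Both $A^{*}A$ and $h$ are positive semidefinite, and their traces have integral $N$.
So $\int|\Delta h|_{1}\leq 4\lambda N$, where $|\cdot|_{1}$ is the trace norm.
The gradient of the scalar Green function is $O(\operatorname{dist}^{-5})$, which is integrable.
Hence $\int|\partial h|_{1}\lesssim\lambda N$.
Since $\partial h=\sqrt{\lambda}\,S^{*}A$, we find $\int|S^{*}A|_{1}\lesssim\sqrt{\lambda}N$.
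Now write
\[
\varphi(\tau)=\int\langle A,(1-SS^{*})Z\rangle+\int\langle S^{*}A,S^{*}Z\rangle.
\]
Estimate the first term by Cauchy--Schwarz and \eqref{eq:frame}, and the second by the duality of the trace and operator norms.
With \eqref{eq:Zbound}, this gives
\begin{equation}\label{eq:step3}
\varphi(\tau)\lesssim\tau^{-3/2}\bigl(\sqrt{N(d+\delta)}+\sqrt{\lambda}N\bigr)\lesssim\tau^{-3/2}\sqrt{\eta}\,N.
\end{equation}

To conclude, let $0<\tau\leq\tau_{1}\leq 1$.
Combine \eqref{eq:step1} at $\tau$, the integral of \eqref{eq:step2} over $[\tau,\tau_{1}]$, and \eqref{eq:step3} at $\tau_{1}$ to get
\[
N\lesssim\bigl(\tau_{1}+\tau_{1}^{-3/2}\sqrt{\eta}\bigr)N+\tau Y/\lambda+\sqrt{NY/\tau}.
\]
Choose $\tau_{1}$ and then $\eta$ so small that the first term can be absorbed and $\sqrt{\lambda}\leq\tau_{1}$.
Taking $\tau=\sqrt{\lambda}$ gives $Y\gtrsim N\sqrt{\lambda}\gtrsim\sqrt{\rho d}$.
\end{proof}

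\subsection{Sections and algebraic dimension}
Put $a=\max\{a(X),1\}$.
The next lemma is a bound of Le Potier--Simpson type with exponent $a$.

\begin{lemma}\label{lem:sections}
If $W$ is a stable reflexive sheaf of slope $\mu\geq 0$ then $h^{0}(W)-r(W)\lesssim r(W)(\mu+\mu^{a})$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:sup}, it suffices to prove $h^{0}(W)\lesssim r(W)(1+\mu)^{a}$ when $a(X)\leq 2$ and $h^{0}(W)>0$.
Choose $0\neq V\subseteq H^{0}(W)$ maximizing $\dim V/k$, where $k$ is the rank of the subsheaf $W'$ generated by $V$.
Then $h^{0}(W)/r(W)\leq\dim V/k$.
The quotient $V\otimes\cO\to W'$ defines a meromorphic map from $X$ to a Grassmannian.
If $a(X)=0$ then this map is constant, so $\dim V=k$.

Otherwise, fix an algebraic reduction~\cite{Uen75}.
This consists of a composition of smooth blowups $\pi:\widetilde{X}\to X$ and a surjection $q:\widetilde{X}\to X_{0}$ onto a projective manifold of dimension $a$ with the same meromorphic functions as $X$.
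Fix an ample class $L$ on $X_{0}$.
The map to the Grassmannian factors through $X_{0}$, so it defines a torsion-free quotient $Q$ of $V\otimes\cO_{X_{0}}$ of rank $k$.
Each subspace of $V$ generates subsheaves of equal rank in $Q$ and in $W$.

Let $Q''$ be the last HN factor of $Q$ with respect to $L$.
The kernel of $V\to H^{0}(Q'')$ generates a subsheaf of rank at most $k-r(Q'')$.
By the choice of $V$, we get $\dim V/k\leq h^{0}(Q'')/r(Q'')$.
Applying Lemma~\ref{lem:sup} on $X_{0}$ to the double duals of the stable factors of $Q''$ gives
\[
\dim V/k\lesssim\bigl(1+L^{a-1}\cdot\ch_{1}(Q)/k\bigr)^{a}.
\]
Stability gives $\omega^{2}\cdot\ch_{1}(W')\leq k\mu$, so it remains to show $L^{a-1}\cdot\ch_{1}(Q)\lesssim\omega^{2}\cdot\ch_{1}(W')$.

The space $\bigwedge^{k}V$ defines a linear system in $|\det Q|$ with base locus of codimension at least two.
Let $P$ be a general member of the moving part of its pullback to $\widetilde{X}$.
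The fixed part lies over the base locus, so $q^{*}L^{a-1}\cdot P$ is $L^{a-1}\cdot\ch_{1}(Q)$ times the class of a general fiber of $q$.
That fiber has positive $\pi^{*}\omega$-volume, so
\[
L^{a-1}\cdot\ch_{1}(Q)\lesssim\pi^{*}\omega^{3-a}\cdot q^{*}L^{a-1}\cdot P.
\]
The right side is $\lesssim\pi^{*}\omega^{2}\cdot P$.
For $a=1$ this is trivial.
For $a=2$, fix an effective $\pi$-exceptional divisor $P'$ such that $C\pi^{*}\omega-P'-q^{*}L$ is K\"ahler, and use that $P$ has no component in common with $P'$.
Finally, $\pi_{*}P$ is the moving part of a divisor in $|\det W'|$, because the two linear systems define the same meromorphic map.
Thus $\pi^{*}\omega^{2}\cdot P\leq\omega^{2}\cdot\ch_{1}(W')$.
\end{proof}

\begin{lemma}\label{lem:excess}
Assume $d>0$ and that $n=\rho/d$ exceeds a constant depending only on $(X,\omega)$.
If $a=1$ then $h^{0}(G)\leq\rho$.
If $a\geq 2$ then $h^{0}(G)-\rho\lesssim d\,n^{-1/(a-1)}$.
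\end{lemma}
\begin{proof}
Suppose $\sigma=h^{0}(G)-\rho$ is positive.
The kernel $K$ of $H^{0}(G)\otimes\cO\to G$ has rank at least $\sigma$, and it has degree at least $-d$ by stability of $G$.
Let $K_{1}\subseteq K$ be a saturated stable subsheaf of maximal slope $-\mu$.
Then $0\leq\mu\leq d/\sigma$.

Let $V\subseteq H^{0}(G)$ be the smallest subspace with $K_{1}\subseteq V\otimes\cO$, so that $V^{*}$ injects into $H^{0}(K_{1}^{\vee})$.
Let $I\neq 0$ be the image of $V\otimes\cO$ in $G$.
By Lemma~\ref{lem:sections},
\[
0<r(I)\leq h^{0}(K_{1}^{\vee})-r(K_{1})\lesssim r(K_{1})(\mu+\mu^{a}).
\]
In particular $\mu>0$.
Subsheaves of $K/K_{1}$ have nonpositive degree, so $I$ has degree at least $\mu\,r(K_{1})$.
By stability of $G$, its degree is at most $r(I)/n$.
Therefore $n\lesssim 1+\mu^{a-1}$.
For large $n$ this is impossible if $a=1$, and gives $d/\sigma\geq\mu\gtrsim n^{1/(a-1)}$ if $a\geq 2$.
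\end{proof}

\section{The asymptotic inequality}
In this section we prove Theorems~\ref{thm:A} and~\ref{thm:B}.
Put $\gamma=2(a-1)/(a+1)$, so that $\gamma=0,\frac{2}{3},1$ for $a=1,2,3$.

\subsection{Bounding morphisms}
\begin{proposition}\label{prop:hom}
Fix $R>0$, and allow constants to depend on $R$.
There is $t_{0}>0$ such that if $\|D\|\leq R$ and $E$ is $\nu_{D,t}$-semistable of slope $\nu$ with $t\geq t_{0}(1+\nu^{2})$, then
\[
\dim\Hom(\cO,E)+\dim\Hom(E,\cO[1])\lesssim(1+\nu^{2}+t^{\gamma})\,c_{D}(E).
\]
\end{proposition}
\begin{proof}
For large $t_{0}$ we may apply Lemma~\ref{lem:line} with $s=-\omega^{2}\cdot D$.
So $E$ lies in $\Coh_{0}(X)$, the tilted heart for $B=0$, and we work in this heart.
Nonzero subobjects of $E$ satisfy $c_{0}>0$ and $g\leq 0$, and quotients satisfy $g\geq 0$, where
\[
g=f_{D,t}-\nu c_{D}=\omega\cdot\ch_{2}-(\omega\cdot D+\nu\omega^{2})\cdot\ch_{1}-T\ch_{0}.
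\]
Here $T=t-\frac{1}{2}\omega\cdot D^{2}-\nu\,\omega^{2}\cdot D$ lies in $[t/2,2t]$.
By Corollary~\ref{cor:support}(2), $|r(E)|+c_{0}(E)\lesssim c_{D}(E)$.

The object $\cO[1]$ is simple in $\Coh_{0}(X)$.
Indeed, a nonzero quotient has the form $W[1]$ for a torsion-free sheaf $W\supseteq\cO$ with $W/\cO$ of dimension at most one, and then $W=\cO$.

Let $V$ be either of the two spaces in the statement.
We may assume $\dim V>|r(E)|$.
We claim that there is a stable reflexive sheaf $G$ of rank $\rho$ and degree $d>0$ with
\begin{gather}
n:=\rho/d\geq(\dim V-|r(E)|)/c_{0}(E),\label{eq:claim1}\\
-\omega\cdot\ch_{2}(G)\leq R\|\ch_{1}(G)\|+|\nu|d+T(h^{0}(G)-\rho).\label{eq:claim2}
\end{gather}

Suppose $V=\Hom(\cO,E)$.
The cone of the evaluation map is an extension
\[
0\to E\to\widetilde{E}\to V\otimes\cO[1]\to 0
\]
with $\Hom(\cO[1],\widetilde{E})=0$.
The sheaf $\cH^{-1}(\widetilde{E})$ has rank at least $\dim V-r(E)$ and degree at least $-c_{0}(E)$.
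Let $K$ be a saturated stable subsheaf of maximal slope, and put $G=K^{\vee}$.
Then $K[1]$ is a subobject of $\widetilde{E}$.
Since $\cO[1]$ is simple, we obtain an exact sequence
\[
0\to F\to K[1]\to V_{1}\otimes\cO[1]\to 0
\]
with $F\subseteq E$ and $V_{1}\subseteq V$.
Surjectivity implies $\dim V_{1}\leq h^{0}(G)$.
Since $\Hom(\cO[1],\widetilde{E})=0$, we have $F\neq 0$, and so $d=c_{0}(F)>0$.
The choice of $K$ gives \eqref{eq:claim1}.
Also $\omega\cdot\ch_{2}(K)\leq\omega\cdot\ch_{2}(K^{\vee\vee})=\omega\cdot\ch_{2}(G)$, so $g(F)\leq 0$ gives \eqref{eq:claim2}.

Suppose $V=\Hom(E,\cO[1])$.
Since $\cO[1]$ is simple, there is an exact sequence
\[
0\to E'\to E\to V^{*}\otimes\cO[1]\to 0.
\]
The sheaf $\cH^{0}(E')$ has rank at least $\dim V+r(E)$ and degree at most $c_{0}(E)$.
Let $W$ be a stable torsion-free quotient of minimal slope, and put $G=W^{\vee\vee}$.
Then $d>0$ and \eqref{eq:claim1} holds.
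The morphism $E'\to W$ is surjective in $\Coh_{0}(X)$.
The pushout of $E$ along it is classified by a linear map $V^{*}\to H^{0}(W)$, with image $V_{1}$ say.
Hence $E$ has a quotient $Q$ which is an extension of $V_{1}\otimes\cO[1]$ by $W$.
Now $g(Q)\geq 0$ gives \eqref{eq:claim2}.
This proves the claim.

By \eqref{eq:claim1}, it suffices to show $n\lesssim 1+\nu^{2}+t^{\gamma}$, and we may assume that $n$ is large.
Let $\sigma$ and $\delta$ be the positive and negative parts of $h^{0}(G)-\rho$.
By \eqref{eq:chernWeil}, \eqref{eq:claim2}, and Proposition~\ref{prop:energy}(1),
\[
Y+t\delta\lesssim(1+|\nu|)d+\sqrt{Y(d+\delta)}+t\sigma.
\]
For large $t_{0}$ the square root can be absorbed, which leaves
\[
Y+t\delta\lesssim(1+|\nu|)d+t\sigma.
\]
One of $\sigma$ and $\delta$ vanishes, so $\delta\lesssim d$.
Thus $d+\delta\lesssim\rho/n$, and Proposition~\ref{prop:energy}(2) gives $Y\gtrsim d\sqrt{n}$.
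Therefore
\[
\sqrt{n}\lesssim 1+|\nu|+t\sigma/d.
\]
By Lemma~\ref{lem:excess}, the last term vanishes if $a=1$ and is $\lesssim t\,n^{-1/(a-1)}$ otherwise.
The bound on $n$ follows.
\end{proof}

\begin{corollary}\label{cor:weak}
There is $t_{0}>0$ such that if $D\in\NS$ and $E$ is $\nu_{D,t}$-semistable of slope $\nu$ with $t\geq t_{0}(1+\nu^{2})$, then
\[
\ch_{3}^{D}(E)\lesssim(1+\nu^{2}+t^{\gamma})\,c_{D}(E).
\]
\end{corollary}
\begin{proof}
The classes of line bundles form a lattice in $\NS$.
So there are line bundles $L_{j}$ and weights $p_{j}\geq 0$ with $\sum p_{j}=1$ such that the classes $x_{j}=\ch_{1}(L_{j})+\frac{1}{2}K_{X}-D$ satisfy $\|x_{j}\|\lesssim 1$ and $\sum p_{j}x_{j}=0$.
Write $\operatorname{td}(X)=e^{-K_{X}/2}(1+\theta)$ with $\theta\in H^{4}(X,\mathbb{Q})$.
Riemann--Roch gives $\chi(L_{j},E)=\int_{X}e^{-x_{j}}(1+\theta)\ch^{D}(E)$.
The terms involving $\ch_{2}^{D}(E)$ cancel in the weighted average, so Corollary~\ref{cor:support}(2) gives
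\[
\ch_{3}^{D}(E)\leq\sum_{j}p_{j}\chi(L_{j},E)+Cc_{D}(E).
\]
The group $\operatorname{Ext}^{i}(L_{j},E)$ vanishes unless $-1\leq i\leq 3$.
By Serre duality,
\[
\chi(L_{j},E)\leq\dim\Hom(L_{j},E)+\dim\Hom(E,L_{j}\otimes K_{X}[1]).
\]
Now apply Proposition~\ref{prop:hom} to $E\otimes L_{j}^{-1}$ and to $E\otimes L_{j}^{-1}\otimes K_{X}^{-1}$.
\end{proof}

\subsection{The projective case}
In this subsection $X$ is projective.
By the hard Lefschetz theorem, $\NS$ is dual to the real span of the rational Hodge classes of degree four, and this span is generated by curves.
So there is a unique $H\in\NS$ which agrees with $\omega$ on all these classes.
It is ample by Kleiman's criterion.
In particular,
\begin{equation}\label{eq:H}
\omega\cdot H^{2}=H^{3}=\kappa^{-2},\qquad H\cdot\ch_{2}^{D}=\omega\cdot\ch_{2}^{D}\quad\text{for all }D\in\NS.
\end{equation}

\begin{lemma}\label{lem:kappa}
Put $\ell=\omega^{2}\cdot H$.
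Then $\kappa\ell\geq 1$ and $\kappa\leq 1$, and $\kappa=1$ only if $\omega=H$.
\end{lemma}
\begin{proof}
The Hodge index theorem for $\omega$ gives $\ell^{2}\geq\omega\cdot H^{2}=\kappa^{-2}$.
Since $H^{2}\cdot(\omega-H)=0$, the Hodge index theorem for $H$ gives $\ell=H^{3}+H\cdot(\omega-H)^{2}\leq\kappa^{-2}$, with equality only if $\omega=H$.
\end{proof}

\begin{proposition}\label{prop:projective}
There are $t_{0},M>0$ such that if $D\in\NS$ and $E$ is $\nu_{D,t}$-semistable of slope $\nu$ with $t\geq t_{0}(1+\nu^{2})$, then
\[
\ch_{3}^{D}(E)\leq\Bigl(\frac{\kappa}{3}t+M+M|\nu|\sqrt{t}\Bigr)c_{D}(E).
\]
\end{proposition}
\begin{proof}
Put $u=t_{0}(1+\nu^{2})$ and
\[
\Phi_{D',\tau}=\ch_{3}^{D'}-\Bigl(\frac{\kappa}{3}\tau+M_{1}\Bigr)c_{D'}.
\]
For large $t_{0}$, Corollary~\ref{cor:weak} provides $0\leq M_{1}\lesssim u$ such that $\Phi_{D',u}\leq 0$ on all $\nu_{D',u}$-semistable objects with slope in $[\nu-1,\nu+1]$, for all $D'\in\NS$.
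We lower the parameter from $t$ to $u$ in equal steps of small length $h$.
Below, constants in terms $O(h)$ and $O(h^{2})$ may depend on $E$ and $t$, but not on $h$.

We first describe one step.
Let $F$ be $\nu_{D',\tau}$-semistable of slope $\nu'\in[\nu-1,\nu+1]$, with $D'\in\NS$ and $u+h\leq\tau\leq t$.
Write
\[
r=r(F),\qquad c=c_{D'}(F),\qquad k=\omega\cdot H\cdot\ch_{1}^{D'}(F),\qquad\theta=|\nu'|/\sqrt{\tau}.
\]
We choose $t_{0}$ so large that $\theta$ is small.
We claim that
\begin{equation}\label{eq:cones}
c\lesssim k\lesssim c,\qquad\min\{c,\kappa k\}\geq\sqrt{2\tau}\,|r|-C\theta c.
\end{equation}
Write $H=\ell\omega+H_{0}$, so that $\ell^{2}-\|H_{0}\|^{2}=\kappa^{-2}$.
In the notation of Lemma~\ref{lem:support}, the sheaf $W$ contributes at least $\ell d-\|H_{0}\|\|\xi\|$ to $k$.
That lemma gives $d\geq z-C\theta d$, where $z^{2}=\|\xi\|^{2}+2\tau r(W)^{2}$.
The reverse Cauchy--Schwarz inequality gives $\ell z-\|H_{0}\|\|\xi\|\geq\kappa^{-1}\sqrt{2\tau}\,r(W)$.
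Since $\ell>\|H_{0}\|$, the contribution of $W$ is also comparable to $d$.
Since $H$ is ample, the torsion of $\cH^{0}(F)$ contributes comparable amounts to $k$ and to $c$.
This proves \eqref{eq:cones}.

Set $s=hr/(k-\nu'\ell r)$ and move to the parameters $(D'+sH,\tau-h)$.
By \eqref{eq:cones}, $|\nu'\ell r|\lesssim\theta k$, so $sr\geq 0$.
The new value of $c$ is $c-s\ell r\leq c$, and the new value of $f$ is $\nu'c-sk+hr+O(h^{2})c$.
By the choice of $s$, the slope of $F$ changes by $O(h^{2})$.
By \eqref{eq:H}, $\ch_{3}$ changes by $-s(\nu'c+\tau r)+O(h^{2})c$.
Hence
\begin{align*}
\Phi_{D'+sH,\tau-h}(F)-\Phi_{D',\tau}(F)
&\geq-s(\nu'c+\tau r)+\frac{\kappa}{3}(hc+\tau s\ell r)-O(h^{2})c\\
&\geq\frac{h}{k}\Bigl(-\tau r^{2}+\frac{\kappa kc}{3}+\frac{\kappa\ell}{3}\tau r^{2}\Bigr)-C\theta hc-O(h^{2})c\\
&\geq-C\theta hc-O(h^{2})c.
\end{align*}
The last line uses $\kappa\ell\geq 1$ and $\kappa kc\geq 2\tau r^{2}-C\theta c^{2}$.
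To finish the step, replace $F$ with its HN factors at the new parameters.
By Lemma~\ref{lem:continuity}, their slopes are $\nu'+O(h)$.

Start from $E$ and apply this step repeatedly to every object obtained, each with its own $D'$.
The sum of $c$ over the objects never increases, and each object has $c\gtrsim 1$ by Corollary~\ref{cor:support}(2).
So the number of steps at which an object splits is bounded independently of $h$.
By induction, all slopes are $\nu+O(h)$, and for small $h$ the process continues until $\tau=u$.
There $\Phi\leq 0$ on every object.
Since $\Phi$ is additive, summing over the steps and letting $h\to 0$ gives
\[
\Phi_{D,t}(E)\lesssim c_{D}(E)\int_{u}^{t}\frac{|\nu|}{\sqrt{\tau}}\,d\tau\lesssim|\nu|\sqrt{t}\,c_{D}(E).
\]
The claim follows because $M_{1}\lesssim 1+\nu^{2}\leq 1+|\nu|\sqrt{t}$.
\end{proof}

\subsection{Proof of Theorems A and B}
We return to an arbitrary compact K\"ahler threefold.

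\begin{theorem}\label{thm:main}
There are $t_{0},M>0$, depending only on $(X,\omega)$, with the following property.
Let $B=D+b\omega$ with $D\in\NS$, and let $E$ be $\nu_{B,t}$-semistable of slope $\nu$ with $t\geq t_{0}(1+b^{2}+\nu^{2})$.
Then, with $\psi$ as in Theorem~\ref{thm:B},
\[
\ch_{3}^{B}(E)\leq\bigl(\psi(t)+M(|b|+|\nu|)\sqrt{t}\bigr)c_{B}(E).
\]
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:line} with $s=-b$, the object $E$ is $\nu_{D,t'}$-semistable of slope $\nu+b$, where $t'=t-\nu b-\frac{1}{2}b^{2}$.
On $E$ we have
\[
c_{D}=c_{B}+br,\qquad\ch_{3}^{D}=\ch_{3}^{B}+b(\nu c_{B}+tr)+\tfrac{1}{2}b^{2}c_{B}+\tfrac{1}{6}b^{3}r.
\]
By Corollary~\ref{cor:support}(2), $|r|\lesssim c_{B}/\sqrt{t}$.
Thus $c_{D}\lesssim c_{B}$, and both $|\ch_{3}^{D}-\ch_{3}^{B}|$ and $|t'c_{D}-tc_{B}|$ are $\lesssim|b|\sqrt{t}\,c_{B}$.
Now apply Corollary~\ref{cor:weak} if $a(X)\leq 2$, and Proposition~\ref{prop:projective} if $a(X)=3$.
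\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}]
Theorem~\ref{thm:B} is the case $\nu=0$ of Theorem~\ref{thm:main}.
If $\omega\notin\NS$ then $\lim_{t\to\infty}\psi(t)/t<\frac{1}{3}$, by Lemma~\ref{lem:kappa} in the projective case.
Also $|b|\sqrt{t}\leq t/\sqrt{t_{0}}$.
Increasing $t_{0}$ therefore gives Theorem~\ref{thm:A}(1).
If $\omega\in\NS$ then $X$ is projective by Kodaira's theorem, and $\kappa=1$.
Replacing $(D,b)$ with $(D+b\omega,0)$ gives Theorem~\ref{thm:A}(2).
\end{proof}

In general, the constant $\psi(t)=M$ for $a(X)\leq 1$ cannot be replaced by a function tending to zero.
To see this, we use a contracted divisor as in~\cite{MS19}.
Let $P\subseteq X$ be the exceptional divisor of the blowup of a point, and take $D=-\frac{1}{2}P$.
Then $\ch^{D}(\cO_{P})=(0,P,0,\frac{1}{24})$.
No subsheaf destabilizes $\cO_{P}$.
A first HN factor of positive rank would have $c\geq\sqrt{2t}$ by Lemma~\ref{lem:support}(1).
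So $\cO_{P}$ is $\nu_{D,t}$-semistable of slope zero as soon as $\sqrt{2t}>\omega^{2}\cdot P$.

\section{Application to Bridgeland stability}
In this section we prove Theorem~\ref{thm:C}.
Fix $B\in\NS+\R\omega$ and write $m=\sqrt{6t}$.
With $g=\ch_{3}^{B}-3tc_{B}$, the central charge is
\[
Z_{B,t}=-\int_{X}e^{-B-im\omega}\ch=-g+im\,f_{B,t}.
\]
Following~\cite{BMT14}, we use Lemma~\ref{lem:HN} to tilt $\Coh_{B}(X)$ at slope zero.
The resulting heart $\mathcal{A}_{B,t}$ consists of the extensions
\[
0\to E^{-1}[1]\to E\to E^{0}\to 0
\]
with $E^{-1},E^{0}\in\Coh_{B}(X)$, where the HN factors of $E^{-1}$ have $\nu_{B,t}\leq 0$ and those of $E^{0}$ have $\nu_{B,t}>0$.
We call all of these the \emph{tilt factors} of $E$.
The sum of $|f|$ over the tilt factors is $f(E)$.

\begin{theorem}\label{thm:stability}
For all sufficiently large $t$, the pair $(Z_{B,t},\mathcal{A}_{B,t})$ is a locally finite stability condition in the sense of~\cite{Bri07}, and all skyscraper sheaves are stable.
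Every semistable object $E$ satisfies
\[
|\ch_{0}(E)|+\|\ch_{1}^{B}(E)\|+|\omega\cdot\ch_{2}^{B}(E)|+|\ch_{3}^{B}(E)|\leq C_{t}|Z_{B,t}(E)|,
\]
where $C_{t}$ is independent of $E$.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:main}, for large $t\geq 1$ we have
\begin{equation}\label{eq:margin}
g\leq-2tc\quad\text{on tilt semistable objects with }|\nu_{B,t}|\leq 1.
\end{equation}
By Corollary~\ref{cor:support}(1), there is $0<\epsilon<1$ such that a tilt semistable object with $|f|<\epsilon$ either is a zero-dimensional sheaf or has $c\geq\epsilon$.
In the latter case \eqref{eq:margin} applies to it.

Call $E\in\mathcal{A}_{B,t}$ \emph{thin} if $f(E)<\epsilon$.
Let $\cP^{+}$ consist of the thin objects for which $E^{0}$ is a zero-dimensional sheaf.
Let $\cP^{-}$ consist of the thin objects with $E^{-1}=0$ and no nonzero morphism from a skyscraper sheaf.
The class $\cP^{+}$ is closed under quotients and $\cP^{-}$ is closed under subobjects.
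Every thin $E$ has a subobject $E_{+}\in\cP^{+}$ with $E_{-}=E/E_{+}\in\cP^{-}$.
By \eqref{eq:margin}:
\begin{itemize}
\item a nonzero object of $\cP^{+}$ has $g\geq\epsilon$, and it has $c\leq-\epsilon$ unless it is a zero-dimensional sheaf;
\item a nonzero object of $\cP^{-}$ has $g\leq-\epsilon$ and $c\geq\epsilon$.
\end{itemize}
Objects with $f=0$ lie in $\cP^{+}$, so $Z_{B,t}$ is a stability function.
It also follows that $\cO_{x}$ is simple in $\mathcal{A}_{B,t}$, and hence stable.

We check the conditions of Lemma~\ref{lem:criterion} for $(x,y)=(f,g)$.
Condition (3) follows from the two properties above.
Next, a subobject $F\subseteq E$ in $\cP^{+}$ has $-c(F)=c(F^{-1})\leq c(E^{-1})$.
So in an ascending chain of such subobjects the successive quotients are eventually zero-dimensional, and the chain stabilizes by Lemma~\ref{lem:points}.
This gives (1).
Similarly, a quotient of $E$ in $\cP^{-}$ has $c\leq c(E^{0})$, so any chain of successively larger such quotients stabilizes.

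Condition (2) is preserved by extensions.
By induction on $\lfloor 3f(E)/\epsilon\rfloor$, we may assume that each $F\subseteq E$ satisfies $f(F)<\epsilon/3$ or $f(E/F)<\epsilon/3$.
If $E$ is thin then $F_{+}\subseteq E_{+}$, and so $g(F)\leq g(F_{+})\leq g(E_{+})$.
Suppose $E$ is not thin.
Then the subobjects with $f<\epsilon/3$ are closed under sums, so those lying in $\cP^{+}$ have a largest member $F_{*}$.
Dually, there is a largest quotient $Q_{*}\in\cP^{-}$ with $f<\epsilon/3$.
Each $F\subseteq E$ now satisfies
\[
g(F)\leq g(F_{+})\leq g(F_{*})\qquad\text{or}\qquad g(E/F)\geq g((E/F)_{-})\geq g(Q_{*}).
\]
This proves (2), so HN filtrations exist.
By (3), $|Z_{B,t}|$ is bounded below by a positive constant on semistable objects.
This implies local finiteness.

Finally, let $E\in\mathcal{A}_{B,t}$ be semistable.
Its subobjects have $g\leq|g(E)|$ and its quotients have $g\geq-|g(E)|$.
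The shifts of the tilt factors with slope in $[-1,0]$ form a subobject, and the tilt factors with slope in $(0,1]$ form a quotient.
By \eqref{eq:margin}, the sum of $c$ over all these factors is at most $|g(E)|/t$.
Each remaining factor has $c\leq|f|$.
Corollary~\ref{cor:support}(1) therefore bounds $|\ch_{0}(E)|+\|\ch_{1}^{B}(E)\|$ by a multiple of $|Z_{B,t}(E)|$.
The other two terms are then bounded by the definitions of $f$ and $g$.
\end{proof}

\end{document}
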